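\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate]{label=\arabic*.}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\renewcommand{\O}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\an}{\mathrm{an}}
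\newcommand{\Div}{\operatorname{Div}}
\newcommand{\Spf}{\operatorname{Spf}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\CPSH}{\operatorname{CPSH}}
\newcommand{\Zp}{\Z[\tfrac1p]}

\begin{document}
\title[The Calabi--Yau Theorem for K\"ahler rigid spaces]{The Calabi--Yau Theorem for K\"ahler rigid spaces in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G22, 32P05, 32U05, 14G17}

\begin{abstract}
We solve the non-archimedean Monge--Amp\`ere equation on smooth proper rigid spaces over $k(\!(\varpi)\!)$, where $k$ is a perfect field of characteristic $p$, in any class that is ample on the special fibre of a formal model. Neither the space nor the class has to be algebraic. To this end, we prove the continuity of plurisubharmonic envelopes and the orthogonality property for such transcendental classes.
\end{abstract}
\maketitle

\section{Introduction}
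By Yau's solution of the Calabi conjecture \cite{Yau}, every K\"ahler class on a compact complex manifold contains a unique K\"ahler form with any prescribed volume form of the correct mass. Kontsevich--Tschinkel \cite{KT} proposed a non-archimedean version of this statement. It was proved by Boucksom--Favre--Jonsson \cite{BFJ15}, with a complement in \cite{BGJKM}, for ample line bundles on smooth projective varieties over discretely valued fields of residue characteristic $0$. It has since become a central tool in the study of degenerations, for example in work on the metric SYZ conjecture \cite{LiSYZ}.

Yau's Theorem involves no algebraicity assumption. There is also a K\"ahler condition in rigid geometry, namely the existence of an ample class on the special fibre of a formal model \cite{Yu}\cite{Li}\cite{HL}. Such a class usually does not lift to the model, and the rigid space need not be algebraic. The known proofs of the non-archimedean Calabi--Yau Theorem rest on sections of high powers of a line bundle, so they do not apply in this situation.

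\subsection{The Calabi--Yau Theorem over $k(\!(\varpi)\!)$}
We remove the algebraicity assumption in characteristic $p$. Let $k$ be a perfect field of characteristic $p>0$ and let $K=k(\!(\varpi)\!)$. Let $X$ be a connected smooth proper rigid space over $K$ of dimension $n\geq 1$, with Berkovich space $X^\an$. By a \emph{K\"ahler form} on $X$ we mean an ample real numerical class $\theta$ on the special fibre of some formal model of $X$. Our main result is:

\begin{Theorem}\label{t:CY-intro}
Let $\theta$ be a K\"ahler form on $X$. Let $\mu$ be a positive Radon measure on $X^\an$ of mass $\int\theta^n$ that is supported on a skeleton. Then there is a continuous $\theta$-plurisubharmonic function $\varphi$ on $X^\an$, unique up to an additive constant, such that
\[(\theta+dd^c\varphi)^n=\mu.\]
\end{Theorem}

Here a skeleton is a finite union of simplices of monomial points (Definition~\ref{d:skeleton}). Examples are finite sets of divisorial points and dual complexes of strict normal crossings models. We do not assume that models of the latter kind exist.

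For instance, let $A_0$ be an ordinary abelian variety of dimension $\geq 2$ over $k=\overline{\mathbb F}_p$. Consider a formal deformation over $k[\![\varpi]\!]$ whose Serre--Tate parameters are $\Z_p$-linearly independent. By \cite{Katz}, no polarisation of $A_0$ lifts, so the generic fibre is not projective. But every ample class on $A_0$ is a K\"ahler form on it. Projective varieties have transcendental K\"ahler forms as well, whenever the Picard number jumps at a smooth projective reduction.

\subsection{Envelopes in transcendental classes}
We deduce Theorem~\ref{t:CY-intro} by the variational method from two results on envelopes. Let $\Delta$ be a skeleton or all of $X^\an$. For $f\in C^0(\Delta)$, let $P_\Delta f$ be the pointwise supremum of all continuous $\theta$-plurisubharmonic functions that are $\leq f$ on $\Delta$.

\begin{Theorem}[Continuity of envelopes]\label{t:env-intro}
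The function $P_\Delta f$ is continuous and $\theta$-pluri\-sub\-harmonic.
\end{Theorem}

\begin{Theorem}[Orthogonality]\label{t:orth-intro}
The measure $(\theta+dd^cP_\Delta f)^n$ is supported on the set of $x\in\Delta$ with $P_\Delta f(x)=f(x)$.
\end{Theorem}

Both statements require us to construct many plurisubharmonic functions on a space that may contain no divisors. We obtain these from Frobenius. Let $L$ be a line bundle on the special fibre and let $m$ be a power of $p$. By way of the ring homomorphism
\[\O/\varpi\to\O/\varpi^m,\qquad a\mapsto a^m,\]
the line bundle $L^m$ extends modulo $\varpi^m$. For a section $s$ of this extension, the function $\frac1m\log|s|$ therefore makes sense wherever it is $\geq\log|\varpi|$. This range \emph{does not shrink as $m\to\infty$}, whereas errors given by a bounded power of $\varpi$ disappear in the limit. We can thus use asymptotic arguments with linear systems at bounded distance from a given potential. For Theorem~\ref{t:orth-intro}, which is infinitesimal in nature, this is enough. For Theorem~\ref{t:env-intro}, we move the potential in finitely many steps.

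This mechanism is specific to characteristic $p$. We do not prove anything about K\"ahler rigid spaces over fields of characteristic $0$, or over fields that are not discretely valued.

\section{Setup and preliminaries}
The constructions in this section are modelled on those for projective varieties in \cite{BFJ16}\cite{BFJ15}. We include proofs because we have neither hyperplane sections nor regular models at our disposal. We normalise the absolute value by $\log|\varpi|=-1$ and write $\|\cdot\|$ for the supremum norm.

\subsection{Models}
A \emph{model} is a normal admissible formal $\O_K$-scheme $\X$ with generic fibre $X$. It is proper by \cite{Lut}. We write $\X_m$ for the scheme cut out by $\varpi^m$, so the special fibre is $\X_1$. It is connected of pure dimension $n$. Since $k$ is perfect, the absolute Frobenius $F:\X\to\X$ is finite, and the rings of affine opens of $\X$ are excellent.

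By a \emph{blow-up} $\pi:\X'\to\X$ we mean the normalisation of an admissible formal blow-up. The blow-ups of any given model are cofinal among all models \cite{BL}. Over an open $\Spf A\subseteq\X$, a blow-up is the completion of a projective birational morphism to $\Spec A$. It carries a $\pi$-ample vertical Cartier divisor $H\leq 0$, where ``vertical'' means supported on the special fibre.

An irreducible component $E$ of $\X_1$ of multiplicity $b_E$ defines a \emph{divisorial point} $x_E\in X^\an$, given by the valuation $b_E^{-1}\mathrm{ord}_E$. Let $\Div(\X)$ be the set of these points. A \emph{vertical fractional ideal} is a coherent sheaf $\fa$ with $\varpi^c\O_\X\subseteq\fa\subseteq\varpi^{-c}\O_\X$ for some $c$. It defines a continuous function $|\fa|$ on $X^\an$, the maximum of the absolute values of local generators. By normality, we have $\fa\subseteq \O_\X$ if and only if $|\fa|\leq 1$ on $\Div(\X)$.

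For a vertical Cartier divisor $D$, set $\varphi_D:=\log|\O(D)|$. The $\Q$-linear combinations of such functions, for varying $\X$, are the \emph{model functions}. If the coefficients lie in $\Zp$, we speak of \emph{$\Zp$-model functions}. Model functions are dense in $C^0(X^\an)$ by \cite[Theorem~7.12]{Gub}. They attain their maximum at divisorial points, so the latter are dense in $X^\an$.

\begin{Lemma}\label{l:relnef}
Let $\pi:\X'\to\X$ be a blow-up and let $D$ be a $\pi$-nef vertical $\Q$-Cartier divisor on $\X'$. Then $\varphi_D$ is a uniform limit of functions $\frac1m\log|\fa|\leq\varphi_D$, where $\fa$ is a vertical fractional ideal on $\X$. In particular, $\varphi_D$ attains its maximum on $\Div(\X)$.
\end{Lemma}
\begin{proof}
For rational $\epsilon>0$, the divisor $D+\epsilon H$ is $\pi$-ample. For $m$ sufficiently divisible, $\O(m(D+\epsilon H))$ is thus generated by its direct image $\fa$. Then $\frac1m\log|\fa|=\varphi_D+\epsilon\varphi_H$. If $\log|\fa|\leq r/s$ on $\Div(\X)$, then $\varpi^r\fa^s\subseteq\O_\X$, so the same bound holds on $X^\an$.
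\end{proof}

\subsection{Forms and plurisubharmonic functions}
Let $N^1(\X_1)$ be the quotient of $\operatorname{Pic}(\X_1)\otimes\R$ by numerical equivalence. A \emph{form} is an element of $\varinjlim_\X N^1(\X_1)$. We stress that we use line bundles on $\X_1$ here, not on $\X$. A form is \emph{nef} if it is represented by a nef class, and \emph{K\"ahler} if it is represented by an ample class on some model. We will freely use the basic properties of these cones \cite{Kle}. We define $dd^c\varphi_D$ as the class of $\O(D)|_{\X_1}$ and abbreviate
\[\theta_\varphi:=\theta+dd^c\varphi.\]
Let $\cH(\theta)$ be the set of model functions $\varphi$ for which $\theta_\varphi$ is nef. Its closure in $C^0(X^\an)$ is denoted by $\CPSH(\theta)$. This is the set of \emph{continuous $\theta$-plurisubharmonic functions}.

\begin{Lemma}\label{l:basic}
Let $\theta$ be a form.
\begin{enumerate}
\item The set $\cH(\theta)$ is stable under finite maxima.
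\item Assume that $\theta$ is ample on $\X$. Then any element of $\CPSH(\theta)$ is a uniform limit of $\Zp$-model functions $\varphi$, each determined on a blow-up $\X'$ of $\X$ on which $\theta_\varphi$ is ample. We can take $\X'$ to dominate any given model.
\end{enumerate}
\end{Lemma}
\begin{proof}
For part 1, we may after scaling consider $\varphi_{D_1}$ and $\varphi_{D_2}$ with $D_1,D_2$ Cartier. On a blow-up, $\O(D_1)+\O(D_2)=\O(D)$ is invertible, and $\varphi_D=\max(\varphi_{D_1},\varphi_{D_2})$. On any integral curve $\Gamma$ in the special fibre, one of the maps $\O(D_i)\to\O(D)$ is non-zero. Hence $D\cdot\Gamma\geq D_i\cdot\Gamma\geq-\theta\cdot\Gamma$.

For part 2, let $\psi\in\cH(\theta)$ be determined on $\X'$ and choose $\epsilon>0$ such that $\theta+\epsilon H$ is ample. For $0<\delta<1$, the function $\varphi=(1-\delta)\psi+\delta\epsilon\varphi_H$ makes $\theta_\varphi$ ample. As ampleness is an open condition, we can move the coefficients into $\Zp$.
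\end{proof}

From now on, $\theta$ denotes a K\"ahler form. The models with projective special fibre are then cofinal, so every form is a difference of nef forms. By part 2 and the openness of the ample cone, the real span of $\cH(\theta)$ contains all model functions.

\subsection{Monge--Amp\`ere measures}\label{s:MA}
For forms $\alpha_1,\dots,\alpha_n$ determined on $\X$, we follow \cite{CL} and set
\[\alpha_1\wedge\dots\wedge\alpha_n:=\sum_E b_E\,(\alpha_1\cdots\alpha_n\cdot E)\,\delta_{x_E},\]
where degrees are taken over $k$. By the projection formula, this does not depend on $\X$. The integral of $\varphi_D$ against this measure is $(\alpha_1\cdots\alpha_n\cdot[D])$. We set $V:=\int\theta^n>0$.

\begin{Lemma}\label{l:hodge}
Let $T$ be a product of $n-1$ nef forms. Then the bilinear form
\[\langle f,g\rangle_T:=-\int f\,dd^cg\wedge T\]
on model functions is symmetric and positive semi-definite.
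\end{Lemma}
\begin{proof}
Let $D,D'$ be effective vertical Cartier divisors with $D+D'\subseteq\X_m$. Filtering $\O_{D+D'}$ in two ways, we see that in the Grothendieck group of coherent sheaves on $\X_m$,
\[[\O_D]-[\O_D(-D')]=[\O_{D'}]-[\O_{D'}(-D)].\]
By d\'evissage, this group agrees with that of $\X_1$. Intersecting both sides with $n-1$ line bundles on $\X_1$ proves the symmetry.

Let now $f$ and $T$ be determined on $\X$, and let $a_0<\dots<a_r$ be the values of $f$ on $\Div(\X)$. After scaling, $f=\varphi_D$ with $D$ Cartier and $a_i\in\Z$. The ideal $\O(D)+\varpi^{-a_i}\O_\X$ has two local generators $u,v$, so its blow-up is locally finite over $\X\times\mathbb P^1$. If $u/v$ is identically $0$ or $\infty$ on a component of the new special fibre, then this component maps onto a component of $\X_1$. Hence $f=a_i$ at every new divisorial point. Doing this for each $i$, we may assume that all $\max(f,a_i)$ are determined on $\X$, while $f$ still only takes the values $a_i$ on $\Div(\X)$.

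Write $f=a_0+\sum_{i=1}^rf_i$ with $f_i:=\min(\max(f,a_{i-1}),a_i)-a_{i-1}$. For $i\leq j$, the functions $f_j$ and $g_i:=a_i-a_{i-1}-f_i$ come from effective divisors without common component. Therefore
\[\langle f_j,f_i\rangle_T=\int f_j\,dd^cg_i\wedge T\geq0.\]
By symmetry, it follows that $\langle f,f\rangle_T\geq 0$.
\end{proof}

In particular, $\int dd^cg\wedge T=0$, so total masses do not change when we add $dd^cg$ to a factor. If $dd^cg=\alpha-\alpha'$ with $\alpha,\alpha'$ nef, we also see that for model functions $\varphi,\psi$,
\[\Big|\int g\,dd^c(\varphi-\psi)\wedge T\Big|\leq\|\varphi-\psi\|\int(\alpha+\alpha')\wedge T.\]
It follows that products of $n$ factors, each of which is a nef form or is $\theta_\varphi$ with $\varphi\in\CPSH(\theta)$, are defined by approximation. They are positive Radon measures, and are weakly continuous under uniform convergence of the potentials. Lemma~\ref{l:hodge} extends by continuity to such products $T$ and to $f,g$ in the span of $\CPSH(\theta)$.

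The \emph{energy} of $\varphi\in\CPSH(\theta)$ is $\mathrm E(\varphi):=\frac1{n+1}\sum_{j=0}^n\int\varphi\,\theta_\varphi^j\wedge\theta^{n-j}$. The symmetry gives the usual identity $\mathrm E(\psi)-\mathrm E(\varphi)=\frac1{n+1}\sum_{j=0}^n\int(\psi-\varphi)\,\theta_\psi^j\wedge\theta_\varphi^{n-j}$. By positivity, the summands decrease with $j$. Hence
\begin{equation}\label{eq:energy}
\mathrm E(\psi)-\mathrm E(\varphi)\leq\int(\psi-\varphi)\,\theta_\varphi^n.
\end{equation}

\subsection{Skeleta}
Let $\Spf A$ be an affine open of a model $\Y$ and let $\xi\in\Spf A$. Suppose that $A_\xi$ is regular, with regular parameters $z_0,\dots,z_r$ such that $\varpi$ is a unit times $\prod z_i^{b_i}$, where all $b_i\geq1$. Write $\widehat A_\xi=\kappa[\![z_0,\dots,z_r]\!]$. For $w\in\R_{\geq0}^{r+1}$ with $\sum b_iw_i=1$, we have the monomial valuation
\[v_w\Big(\sum c_\nu z^\nu\Big):=\min\{w\cdot\nu\mid c_\nu\neq0\}.\]
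The ideal $\{v_w\geq\lambda\}$ of $A_\xi$ is generated by the $z^\nu$ with $w\cdot\nu\geq\lambda$. The valuation $v_w$ defines a point $x_w\in X^\an$ which depends continuously on $w$.

\begin{Definition}\label{d:skeleton}
We call the set of all $x_w$ a \emph{simplex}. A \emph{skeleton} is a non-empty finite union of simplices, which may come from different models.
\end{Definition}

The simplices with $r=0$ are the divisorial points. In general, the point of a simplex where all $w_i$ are equal is divisorial, as we see by blowing up the closure of $\xi$.

\subsection{A Harnack inequality}
We need a lower bound for plurisubharmonic functions on skeleta. On a regular model, this is obtained in \cite{BFJ16} from the Laplacian of the dual graph. In our setting, resolution of singularities of surfaces provides a substitute:

\begin{Lemma}\label{l:graph}
Let $\omega$ be an ample class on a model $\X$. There are a finite set $I\supseteq\Div(\X)$ of divisorial points, a connected graph with vertex set $I$, and model functions $(g_x)_{x\in I}$ such that
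\[dd^cg_x\wedge\omega^{n-1}=\sum_{y\in I}c_{xy}(\delta_y-\delta_x),\]
where $c_{xy}\geq0$, and $c_{xy}>0$ whenever $x$ and $y$ are adjacent.
\end{Lemma}
\begin{proof}
Since $\X$ is normal, it has finitely many non-regular points of codimension $2$. By Lipman's Theorem \cite{Lip}, an excellent normal scheme of dimension $2$ is resolved by finitely many normalised blow-ups of closed points. Blowing up the closures of the points that occur, we find $\pi:\X'\to\X$ and a closed set $B\subseteq\X_1$ of dimension $\leq n-2$ such that $\X'$ is regular outside $\pi^{-1}(B)$. Consider the components of $\X'_1$, as well as the components of their pairwise intersections. We add to $B$ all their images which have dimension $\leq n-2$.

Let $I$ be the set of components of $\X'_1$ that do not map into $B$. We call two of them adjacent if they meet outside $\pi^{-1}(B)$. Let $\X''\to\X'$ be the blow-up of the product of the ideals of all $E\in I$. This is an isomorphism outside $\pi^{-1}(B)$. The ideal of $E$ defines an effective Cartier divisor $D_E$ on $\X''$, and we set $g_{x_E}:=\varphi_{D_E}$.

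Let $G$ be a component of $\X''_1$. If $G$ maps into $B$, then $(D_E\cdot\omega^{n-1}\cdot G)=0$. Otherwise $G\in I$. If moreover $G\neq E$, then $D_E|_G$ is effective, so this number is $\geq0$. It is $>0$ when $G$ is adjacent to $E$, because $D_E|_G$ then has a component whose image in $\X_1$ has dimension $n-1$. As the total mass is $0$, we get the desired formula.

It remains to see that the graph is connected. The fibres of $\pi$ are connected, so it suffices to show that $\X_1\setminus B$ is connected. If not, then $\X_1=Y\cup Y'$ for two unions of components with $\emptyset\neq Y\cap Y'\subseteq B$. At a generic point $z$ of $Y\cap Y'$, the punctured spectrum of $\widehat\O_{\X,z}/\varpi$ is then disconnected. But $\widehat\O_{\X,z}$ is a complete local domain of dimension $\geq3$. By Grothendieck's Connectedness Theorem \cite[XIII, Th\'eor\`eme~2.1]{SGA2}, the quotient of such a ring by one element has connected punctured spectrum.
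\end{proof}

\begin{Proposition}\label{p:harnack}
For any skeleton $\Delta$ there is $R>0$ such that every $\varphi\in\cH(\theta)$ satisfies $\varphi\geq\sup\varphi-R$ on $\Delta$.
\end{Proposition}
\begin{proof}
We may assume $\sup\varphi=0$. We first treat a divisorial point. Choose a model $\X$ with an ample class $\omega$ such that $\theta$ is determined on $\X$ and the point lies in $\Div(\X)$. In the notation of Lemma~\ref{l:graph}, we have
\[\sum_yc_{xy}(\varphi(y)-\varphi(x))=\int g_x\,(\theta_\varphi-\theta)\wedge\omega^{n-1}\geq-2\|g_x\|\int\theta\wedge\omega^{n-1}.\]
Since $\varphi\leq0$, a lower bound for $\varphi(x)$ thus gives a lower bound at all neighbours of $x$. By Lemma~\ref{l:relnef}, $\varphi$ vanishes at some point of $I$. Hence it is uniformly bounded on $I$.

Let now $\Delta$ be a simplex coming from a model $\Y$. Choose a blow-up of $\Y$ on which $\theta$ is determined, and on it a vertical divisor $H\leq0$ such that $H-\theta$ is nef over $\Y$. Then Lemma~\ref{l:relnef} shows that $\psi:=\varphi+\varphi_H\leq 0$ is a uniform limit of functions $\frac1m\log|\fa|$ with $\fa\subseteq\O_\Y$. Let $b:=\sum b_i$ and $w^0:=(1/b,\dots,1/b)$. All $w$ satisfy $w_i\leq1$, so $v_w(\fa)\leq b\,v_{w^0}(\fa)$. Thus $\psi(x_w)\geq b\,\psi(x_{w^0})$, and we conclude because $x_{w^0}$ is divisorial.
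\end{proof}

\section{Continuity of envelopes}
Let $\Delta$ be a skeleton or all of $X^\an$. For $f\in C^0(\Delta)$, we call $\psi\in\cH(\theta)$ a \emph{candidate} if $\psi\leq f$ on $\Delta$, and set
\[P_\Delta f=P_{\theta,\Delta}f:=\sup\{\psi\mid\psi\text{ is a candidate}\}.\]
By approximation, allowing all $\psi\in\CPSH(\theta)$ gives the same function. It is bounded by Proposition~\ref{p:harnack}, and we have $\|P_\Delta f-P_\Delta f'\|\leq\|f-f'\|$. In this section we prove:

\begin{Theorem}\label{t:env}
\begin{enumerate}
\item For any $f\in C^0(\Delta)$, we have $P_\Delta f\in\CPSH(\theta)$.
\item If $\Delta$ is a skeleton, then $\{\varphi|_\Delta\mid\varphi\in\cH(\theta),\ \sup\varphi=0\}$ is relatively compact in $C^0(\Delta)$.
\end{enumerate}
\end{Theorem}

Both parts will follow from an analogue of Demailly's approximation theorem \cite{Dem}. As in the projective case considered in \cite{GJKM}, we use test ideals for this. Their global generation comes from Castelnuovo--Mumford regularity, by an argument of Keeler, Schwede and Musta\c{t}\u{a} \cite{Kee}\cite{Schw}\cite{Mus}. The new point is that this argument can be run on the thickenings $\X_m$, with an auxiliary ample line bundle that only exists on $\X_1$. The singularities of the model then cost a bounded power of $\varpi$. That Frobenius makes such losses negligible is familiar from perfectoid geometry, see \cite[Proposition~6.10]{Sch}\cite[\S3]{Heu}.

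\subsection{Line bundles modulo $\varpi^m$}
For $q=p^e$, the morphism $F^e$ maps $\X_{qm}$ to $\X_m$. Any line bundle $M$ on $\X_m$ thus gives a line bundle $F^{e*}M$ on $\X_{qm}$ whose restriction to $\X_m$ is $M^q$.

\begin{Definition}
We call $\theta$ \emph{liftable on $\X$} if it is ample on $\X$ and there is a power $m$ of $p$ such that $m\theta$ is the class of a line bundle on $\X_m$.
\end{Definition}

The same then holds for all larger powers of $p$. The class of an ample line bundle on $\X_1$ is liftable, with $m=1$. If $\theta$ is liftable on $\X$, and $\varphi=\varphi_D$ and $\X'$ are as in Lemma~\ref{l:basic}.2, then $\theta_\varphi$ is liftable on $\X'$, as we can twist by $\O(mD)$ for large $m$. This is the reason for working with $\Zp$-coefficients.

For a section $s$ of a line bundle $M$ on $\X_m$, let $\fa_s\subseteq\O_\X$ be the ideal of its zero scheme. It contains $\varpi^m$. We set $|s|:=|\fa_s|$. In terms of a local lift $\tilde s$ in a trivialisation,
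\[\log|s|=\max(\log|\tilde s|,-m).\]
In particular, $-m\leq\log|s|\leq0$, and $|\cdot|$ satisfies the ultrametric inequality.

\begin{Lemma}\label{l:section}
Let $\alpha\in N^1(\X_1)$ be such that $\alpha$ and $\alpha-c_1(M)$ are nef. Then $\log|s|\in\cH(\alpha)$ for all $s\in H^0(\X_m,M)$.
\end{Lemma}
\begin{proof}
On the blow-up of $\fa_s$, this ideal generates a line bundle $N$ with class $dd^c\log|s|$. Let $\Gamma$ be an integral curve in the special fibre. If $\varpi^m\in\fa_s$ has non-zero image in $N|_\Gamma$, then $N\cdot\Gamma\geq0$. Otherwise $N|_\Gamma$ is a quotient of the pullback of $\fa_s/\varpi^m\O_\X$, which in turn is a quotient of $M^{-1}$. Hence $N\cdot\Gamma=-M\cdot\Gamma$. In both cases, $(\alpha+N)\cdot\Gamma\geq0$.
\end{proof}

\subsection{Estimates for the Cartier operator}
If $T_1,\dots,T_n$ are \'etale coordinates on $X$, then $\varpi,T_1,\dots,T_n$ is a $p$-basis of $\O_X$. Hence $\omega_X:=\Omega^{n+1}_{\O_X/\O_X^p}$ is a line bundle, and the Cartier operator $C:F_*\omega_X\to\omega_X$ generates $\mathcal Hom(F_*\omega_X,\omega_X)$ as an $F_*\O_X$-module.

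On any sufficiently large model $\X$, we can extend $\omega_X$ to a line bundle $\cK$ by \cite{BL}. We have $C(\cK)\subseteq\varpi^{-c}\cK$ for some $c\geq 0$. After replacing $\cK$ by $\varpi^{-pc}\cK$, we may and do assume that $C(\cK)\subseteq\cK$. For a vertical ideal $\fa\subseteq\O_\X$, we then define a vertical ideal $C(\fa)\subseteq\O_\X$ by
\[C(\fa)\,\cK=C(F_*(\fa\cK)).\]

\begin{Lemma}\label{l:cartier}
Let $\Delta$ be a skeleton. There is $c_0$ such that for all $\fa$ and all $e\geq1$,
\begin{enumerate}
\item $\log|C^e(\fa)|\geq p^{-e}\log|\fa|-c_0$ on $X^\an$,
\item $\log|C^e(\fa)|\leq p^{-e}\log|\fa|+c_0$ on $\Delta$.
\end{enumerate}
\end{Lemma}
\begin{proof}
It suffices to treat $e=1$, since the errors then add up to a geometric series.

For part 1, let $\Spf A\subseteq\X$ be an open on which $\cK$ is trivial, so that $C$ becomes a $p^{-1}$-linear map $\tau:A\to A$. Let $A':=A[\frac1\varpi]$. The $A'$-module $F_*A'$ is finite projective, and its dual is generated over $F_*A'$ by $\tau$. Hence there are finitely many $a_i,a_i'\in A'$ such that
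\[h=\sum_ia_i'\,\tau(a_ih)^p\quad\text{for all }h\in A'.\]
We can rescale to arrange that $a_i\in A$. For $h\in\fa$, we then have $\tau(a_ih)\in C(\fa)$. Therefore $|\fa|\leq\max_i\|a_i'\|\cdot|C(\fa)|^p$.

For part 2, we may assume that $\Delta$ is a simplex, coming from a point $\xi\in\Spf A$ of some other model. Let $U$ be the generic fibre of $\Spf A$. We endow $\omega_X$ with the continuous metric defined by $\cK$. It suffices to find $c$ such that
\begin{equation}\label{eq:cartier}
|C(\eta)|(x)\leq c\,|\eta|(x)^{1/p}
\end{equation}
for all $x\in\Delta$ and all sections $\eta$ of $\omega_X$ on a rational subdomain of $U$ containing $x$. The operator $C$ is continuous and $C(\eta/g)=C(g^{p-1}\eta)/g$, so we only need to consider $\eta\in\omega_X(U)$.

As $A_\xi$ is factorial, we can shrink $\Spf A$ around $\xi$ so that $\omega_X|_U$ has a generator. Its norm is bounded above and below on $U$. Using this generator, $C$ becomes a $p^{-1}$-linear map $\tau$ with $\tau(A_\xi)\subseteq\varpi^{-c'}A_\xi$ for some $c'$. Any $h\in A_\xi$ is a finite sum $\sum h_\nu z^\nu$ with $h_\nu\in A_\xi$ and $w\cdot\nu\geq v_w(h)$. We have $\tau(h_\nu z^\nu)\in z^{\lfloor\nu/p\rfloor}\varpi^{-c'}A_\xi$. Since $\sum w_i\leq1$, this shows that $v_w(\tau(h))\geq v_w(h)/p-1-c'$, which implies \eqref{eq:cartier}.
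\end{proof}

\subsection{Uniform approximation}

\begin{Proposition}\label{p:approx}
Let $\Delta$ be a skeleton. Let $\X$ be a model that carries $\cK$ as above and on which $\theta$ is liftable. Then there is $c>0$ with the following property.

Let $m>c$ be a power of $p$ and let $M$ be a line bundle on $\X_m$ of class $m\theta$. For any $\psi\in\cH(\theta)$ with $-1\leq\psi\leq0$, there are $s_1,\dots,s_l\in H^0(\X_m,\cK\otimes M)$ such that $u:=\frac1m\max_i\log|s_i|$ satisfies
\[u\geq\psi-c/m\ \text{ on }X^\an,\qquad u\leq\psi+c/m\ \text{ on }\Delta.\]
\end{Proposition}
\begin{proof}
Fix a very ample line bundle $L$ on $\X_1$ and an integer $d$ such that $d\theta-nc_1(L)$ is ample. Assume $m>d$. Let $\psi$ be determined on the blow-up $\pi:\X'\to\X$. For $\psi':=(1-\frac dm)\psi$, we have
\[m\theta_{\psi'}-nc_1(L)=(m-d)\theta_\psi+(d\theta-nc_1(L)).\]
This is the sum of a nef class and the pullback of an ample class. We add a small multiple of $\varphi_H$ to $\psi'$ and move the coefficients. This gives a $\Zp$-model function $\varphi=\varphi_D\leq0$ on $\X'$ such that
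\[\|\varphi-\psi\|\leq(d+1)/m\quad\text{and}\quad m\theta_\varphi-nc_1(L)\text{ is ample on }\X'.\]

For $0\leq i\leq n$, let $N_i:=M|_{\X_1}\otimes L^{-i}$. Then $\pi^*N_i(mD)$ is an ample $\Q$-line bundle on $\X_1'$, and $D$ is $\pi$-ample. By Serre's Theorems, we can choose $q=p^e$ so large that $qmD$ is Cartier and the following hold:
\begin{enumerate}[(a)]
\item The sheaf $\O(qmD)$ is generated by $\fa:=\pi_*\O(qmD)\subseteq\O_\X$ and has no higher direct images.
\item We have $H^j(\X_1',\pi^*(\cK\otimes N_i^q)(qmD))=0$ for $j>0$ and $0\leq i\leq n$.
\end{enumerate}
Here $q$ depends on $\psi$, but this will not affect the estimates. By (a), we have $\log|\fa|=qm\varphi$ and $R\pi_*(\O(qmD)/\varpi)=\fa/\varpi\fa$.

Consider the coherent $\varpi$-torsion-free sheaf $\cG:=F^e_*(\fa\cK)$. By the projection formula,
\[(\cG/\varpi\cG)\otimes N_i=F^e_*\big((\fa\cK/\varpi^q\fa\cK)\otimes F^{e*}N_i\big).\]
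The sheaf in brackets is a successive extension of $q$ copies of $(\fa/\varpi\fa)\otimes\cK\otimes N_i^q$. So it has no higher cohomology by (b). Consequently, $(\cG/\varpi\cG)\otimes M$ is $0$-regular with respect to $L$, hence globally generated. It also has vanishing $H^1$, so its sections lift successively to $(\cG/\varpi^m\cG)\otimes M$. By Nakayama's Lemma, the latter sheaf is generated by finitely many global sections.

Let $s_1,\dots,s_l$ be their images under $C^e:\cG\to\cK$. Then $\sum_i\fa_{s_i}=C^e(\fa)+\varpi^m\O_\X$, that is,
\[u=\max\big(\tfrac1m\log|C^e(\fa)|,-1\big).\]
By Lemma~\ref{l:cartier}, the function $\frac1m\log|C^e(\fa)|$ is $\geq\varphi-c_0/m$ on $X^\an$ and $\leq\varphi+c_0/m$ on $\Delta$. Since $\psi\geq-1$, we can take $c=c_0+d+1$.
\end{proof}

We can now deal with envelopes that stay close to a given potential:

\begin{Corollary}\label{c:window}
In the situation of Proposition~\ref{p:approx}, let $f\in C^0(\Delta)$ be such that $-1\leq P_\Delta f\leq0$. Then $P_\Delta f\in\CPSH(\theta)$.
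\end{Corollary}
\begin{proof}
We have $f\geq-1$. By Lemma~\ref{l:basic}.1, $P_\Delta f$ is therefore the supremum of the candidates $\psi$ with $-1\leq\psi\leq0$. Fix $m$ and $M$, and consider all sections that Proposition~\ref{p:approx} attaches to all these $\psi$. They lie in a finite-dimensional $k$-vector space, so finitely many of them, say $s_1,\dots,s_l$, span the others. Then $u:=\frac1m\max_i\log|s_i|$ satisfies
\[u\geq P_\Delta f-c/m\ \text{ on }X^\an,\qquad u\leq f+c/m\ \text{ on }\Delta.\]
Let $d'\geq0$ be an integer such that $d'\theta-c_1(\cK)$ is nef. By Lemmas~\ref{l:section} and \ref{l:basic}.1, the function $v:=\frac m{m+d'}u$ lies in $\cH(\theta)$. We have $\|u-v\|\leq d'/m$, so $v\leq P_\Delta f+(c+d')/m$. It follows that $\|v-P_\Delta f\|\leq(c+d')/m$. Now let $m\to\infty$.
\end{proof}

For the compactness statement, we need one more observation:

\begin{Lemma}\label{l:finite}
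Let $N$ be a line bundle on $\X_m$ and let $\Delta$ be a skeleton. Then the functions $\log|s|$ for $s\in H^0(\X_m,N)$ have only finitely many different restrictions to $\Delta$.
\end{Lemma}
\begin{proof}
We may assume that $\Delta$ is a simplex coming from $\xi\in\Spf A$. Cover the generic fibre of $\Spf A$ by finitely many rational subdomains $W$, each lying over an affine open of $\X$ that trivialises $N$. Let $s_1,\dots,s_l$ be a $k$-basis of $H^0(\X_m,N)$. On $W$, we can approximate local lifts of the $s_j$ up to $|\varpi|^m$ by fractions $h_j/g$, where $h_j,g\in A$ and $g$ is invertible on $W$. For $\lambda_j\in k$, we then have on $W$
\[\textstyle\log|\sum\lambda_js_j|=\max\big(\log|\sum\lambda_jh_j|-\log|g|,\,-m\big).\]

Note that $k\subseteq\kappa$ since $k$ is perfect. It remains to see that for $h$ in a finite-dimensional $k$-subspace of $\kappa[\![z_0,\dots,z_r]\!]$, there are only finitely many functions $w\mapsto v_w(h)$. By Dickson's Lemma, the set of exponents that occur in this subspace has finitely many minimal elements. All $h$ in which each of these occurs give the same function. The other $h$ lie in finitely many proper subspaces, so we conclude by induction on the dimension.
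\end{proof}

\subsection{Proof of Theorem~\ref{t:env}}\label{s:proof-env}
We start with two reductions for part 1. Suppose that $\Delta=X^\an$. By density, we may assume that $f$ is a model function. If $f$ and $\theta$ are determined on $\X$, then Lemma~\ref{l:relnef} applied to $\psi-f$ for $\psi\in\cH(\theta)$ shows that $P_\Delta f=P_{\Div(\X)}f$. We may thus assume that $\Delta$ is a skeleton.

Second, let $\theta$ be ample on $\X$. Choose rational numbers $\epsilon_j\to0$ and rational classes $\theta_j$ on $\X$ such that $\theta-\theta_j$ and $\theta_j-(1-\epsilon_j)\theta$ are ample. Then
\[(1-\epsilon_j)P_{\theta,\Delta}\big(f/(1-\epsilon_j)\big)\leq P_{\theta_j,\Delta}f\leq P_{\theta,\Delta}f.\]
Since $P_{\theta,\Delta}f$ is bounded, this shows that
\begin{equation}\label{eq:rational}
P_{\theta_j,\Delta}f\to P_{\theta,\Delta}f\quad\text{uniformly.}
\end{equation}
As $\cH(\theta_j)\subseteq\cH(\theta)$, we may assume that $\theta$ is rational. After multiplying $\theta$ and $f$ by an integer, $\theta$ is liftable on $\X$.

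We now add $\Div(\X)$ to $\Delta$ and extend $f$ to the new points by the value $\sup P_\Delta f$. This does not change $P_\Delta f$, and it ensures that $P_\Delta0=0$ by Lemma~\ref{l:relnef}. We can pass from $0$ to $f$ in finitely many steps of size $\leq\frac18$. It therefore suffices to show that
\[P_\Delta f_1\in\CPSH(\theta)\ \text{ and }\ \|f_1-f_2\|\leq\tfrac18\quad\Longrightarrow\quad P_\Delta f_2\in\CPSH(\theta).\]
By Lemma~\ref{l:basic}.2, there is a $\Zp$-model function $\varphi$ with $\|P_\Delta f_1+\frac12-\varphi\|\leq\frac18$ such that $\theta_\varphi$ is liftable on a model to which $\omega_X$ extends. Then
\[P_{\theta_\varphi,\Delta}(f_2-\varphi)=P_{\theta,\Delta}f_2-\varphi\]
takes values in $[-\frac34,-\frac14]$. By Corollary~\ref{c:window}, it lies in $\CPSH(\theta_\varphi)$. This proves part 1.

For part 2, choose a liftable form $\theta'$ on a model to which $\omega_X$ extends, such that $\theta'-\theta$ is nef. Let $R\geq1$ be an integer as in Proposition~\ref{p:harnack}. For $\varphi\in\cH(\theta)$ with $\sup\varphi=0$, the function $\psi:=\max(\varphi/R,-1)$ lies in $\cH(\theta')$ and equals $\varphi/R$ on $\Delta$. By Proposition~\ref{p:approx} and Lemma~\ref{l:finite}, it is within $c/m$ of a finite subset of $C^0(\Delta)$ that does not depend on $\varphi$. As $m$ can be arbitrarily large, the set in question is totally bounded.\qed

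\section{The orthogonality property}
Let again $\Delta$ be a skeleton or all of $X^\an$. By Theorem~\ref{t:env}, envelopes have a Monge--Amp\`ere measure. We now determine its support:

\begin{Theorem}\label{t:orth}
Let $f\in C^0(\Delta)$ and $\varphi:=P_\Delta f$. Then $\theta_\varphi^n$ is supported on the contact set $\{x\in\Delta\mid\varphi(x)=f(x)\}$.
\end{Theorem}

As in \cite{BB}\cite{BFJ15}, this implies that the energy of envelopes is differentiable:

\begin{Corollary}\label{c:diff}
For all $f,h\in C^0(\Delta)$, we have
\[\frac{d}{dt}\Big|_{t=0}\mathrm E(P_\Delta(f+th))=\int_\Delta h\,\theta_{P_\Delta f}^n.\]
\end{Corollary}
\begin{proof}
Write $\varphi_t:=P_\Delta(f+th)$. On the support of $\theta^n_{\varphi_s}$, we have $\varphi_t-\varphi_s\leq(t-s)h$. Applying \eqref{eq:energy} in both directions, we obtain
\[t\int_\Delta h\,\theta_{\varphi_t}^n\leq\mathrm E(\varphi_t)-\mathrm E(\varphi_0)\leq t\int_\Delta h\,\theta_{\varphi_0}^n.\]
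The result follows because $\varphi_t\to\varphi_0$ uniformly.
\end{proof}

For line bundles, orthogonality is proved in \cite{BGJKM}\cite{BGM} by comparing the energy with volumes of spaces of sections. In our setting, there are no such spaces. Instead, we produce a single small section modulo $\varpi^N$, by a dimension count of the kind used in Siu's inequality and in its arithmetic version due to Yuan \cite{Yuan}.

\begin{Proposition}\label{p:morse}
Assume that $\theta$ is liftable on some model. Let $g=-\varphi_G$ for an effective vertical Cartier divisor $G$. Then there are a nef form $\alpha$ and $\epsilon_0>0$ with the following property.

For all $\epsilon\in\Zp$ with $0<\epsilon<\epsilon_0$, all $\varphi\in\CPSH(\theta)$ and all $\delta>0$, there is $\psi\in\cH(\theta)$ such that
\[\psi\leq\varphi+\epsilon g\qquad\text{and}\qquad\sup(\psi-\varphi)\geq\frac\epsilon V\int g\,(\theta_\varphi+\epsilon\alpha)^n-\delta.\]
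\end{Proposition}
It is essential that $\epsilon_0$ does not depend on $\varphi$. This is where we use that $N\theta$ lifts to an order that grows linearly in $N$.
\begin{proof}
Let $G$ live on a model $\X$ with projective special fibre, and choose $b$ such that $G\subseteq\X_b$. By Frobenius pullback, $\X_b$ carries an ample line bundle. Hence there is a line bundle $L$ on $\X_b$ such that $L$ and $L(G)$ are globally generated. We set $\alpha:=c_1(L)$ and choose $\epsilon_0$ such that
\[\epsilon_0\,b\int(\theta+\epsilon_0\alpha)^n<V.\]
In particular, $\epsilon_0b<1$.

The integral in the statement is continuous in $\varphi$, and we may subtract small constants from $\psi$. By Lemma~\ref{l:basic}.2, we can therefore assume that $\varphi$ is a $\Zp$-model function and that $\theta_\varphi$ is liftable on a model $\X'$ dominating $\X$. We pull back $G$ and $L$ to $\X'$. Choose a power $m\geq b$ of $p$ with $\epsilon m\in\Z$, and a line bundle $M$ on $\X'_m$ of class $m\theta_\varphi$. For $q=p^e$, we set
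\[N:=qm,\qquad J:=\epsilon N,\qquad M_q:=F^{e*}M,\qquad W:=H^0(\X'_N,M_q).\]

For large $q$, the sheaf $M^q|_{\X_1'}$ has no higher cohomology. Its space of sections has dimension
\[r=VN^n/n!+O(N^{n-1}).\]
It follows that for any $a\leq N$, the restriction $W\to H^0(\X'_a,M_q)$ is surjective and its target has dimension $ar$ over $k$.

On the other hand, $JG$ is a closed subscheme of $\X_N'$ since $Jb\leq N$. The sheaf $M_q|_{JG}$ is a successive extension of the sheaves $M^q(-jG)|_G$ for $0\leq j<J$. The line bundle $L(G)^j\otimes L^{J-j}$ is globally generated. After extending $k$, it thus has a section on $G$ that does not vanish at any associated point. Multiplication by this section embeds $M^q(-jG)|_G$ into $(M^q\otimes L^J)|_G$. The latter is the $q$-th power of a fixed ample line bundle on $G$. Hence
\[\ell:=\dim_kH^0(JG,M_q)\leq J\cdot\dim_kH^0(G,M^q\otimes L^J)=\frac{\epsilon N^{n+1}}{n!}\int(-g)\,(\theta_\varphi+\epsilon\alpha)^n+O(N^n).\]
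Let $a:=\lfloor\ell/r\rfloor+1$. Since $0\leq-g\leq b$, we have
\begin{equation}\label{eq:count}
\limsup_{q\to\infty}\frac aN\leq\frac\epsilon V\int(-g)\,(\theta_\varphi+\epsilon\alpha)^n<1.
\end{equation}

So for large $q$, we have $a\leq N$ and $ar>\ell$. Comparing codimensions in $W$, we find $s\in W$ that vanishes on $JG$ but not on $\X_a'$. The first property says that $\log|s|\leq Jg$. By normality of $\X'$, the second says that $\log|s|>-a$ at some point of $\Div(\X')$. By Lemma~\ref{l:section}, the function
\[\psi:=\varphi+\tfrac1N\log|s|\]
lies in $\cH(\theta)$. It satisfies $\psi\leq\varphi+\epsilon g$ and $\sup(\psi-\varphi)>-a/N$. We conclude by \eqref{eq:count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:orth}]
Suppose first that $\theta$ is rational. After scaling, it is liftable. Let $Z$ be the contact set. By density of model functions, it suffices to prove that $\int h\,\theta_\varphi^n\leq0$ for any model function $h$ with $h<0$ on $Z$. After scaling $h$, we can write $h=g+b$, where $b\in\Z$ and $g$ is as in Proposition~\ref{p:morse}.

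On the compact set $\Delta\cap\{h\geq0\}$, the continuous function $f-\varphi$ is positive. So for small $\epsilon>0$, we have $\varphi+\epsilon h\leq f$ on $\Delta$. For $\psi$ as in Proposition~\ref{p:morse}, the function $\psi+\epsilon b$ is then a candidate. Hence $\psi+\epsilon b\leq\varphi$ on all of $X^\an$. Letting $\delta\to0$, we deduce that
\[\frac1V\int g\,(\theta_\varphi+\epsilon\alpha)^n\leq-b.\]
For $\epsilon\to0$, this gives $\int h\,\theta_\varphi^n\leq0$.

In general, let $\theta_j$ be as in \S\ref{s:proof-env} and set $\varphi_j:=P_{\theta_j,\Delta}f$. By the first case, $\mu_j:=(\theta_j+dd^c\varphi_j)^n$ is supported on $\Delta$ and $\int_\Delta(f-\varphi_j)\,d\mu_j=0$. Since $\theta-\theta_j$ is nef, $\theta_{\varphi_j}^n-\mu_j$ is a positive measure, and its mass $V-\int\theta_j^n$ tends to $0$. By \eqref{eq:rational}, it follows that $\mu_j\to\theta_\varphi^n$ weakly. Thus $\theta_\varphi^n$ is supported on $\Delta$ and $\int_\Delta(f-\varphi)\,\theta_\varphi^n=0$.
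\end{proof}

\section{The Monge--Amp\`ere equation}
We can now combine the last two sections to prove Theorem~\ref{t:CY-intro}, in the following more precise form:

\begin{Theorem}\label{t:CY}
Let $\theta$ be a K\"ahler form on $X$.
\begin{enumerate}
\item Let $\mu$ be a positive Radon measure of mass $V$ on a skeleton $\Delta$. Then there is $\varphi\in\CPSH(\theta)$ with $\theta_\varphi^n=\mu$ and $\varphi=P_\Delta(\varphi|_\Delta)$.
\item If $\varphi,\psi\in\CPSH(\theta)$ satisfy $\theta_\varphi^n=\theta_\psi^n$, then $\varphi-\psi$ is constant.
\end{enumerate}
\end{Theorem}

\begin{Remark}
If $\theta$ comes from a line bundle on the whole model, then $X$ is projective by formal GAGA. The earlier results over non-trivially valued fields that we know of all concern this case. They compare to Theorem~\ref{t:CY} as follows:
\begin{enumerate}
\item For curves, the theorem is part of Thuillier's potential theory \cite{Thu}. In higher dimension and residue characteristic $0$, existence is proved in \cite{BFJ15}\cite{BGJKM}. We follow the same variational strategy, which goes back to \cite{KT} and \cite{BBGZ}.
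\item For projective varieties in residue characteristic $p$, existence is proved in \cite{GJKM} and \cite{FGK} in low dimension or under hypotheses on resolution of singularities.
\item Uniqueness for line bundles is due to Yuan--Zhang \cite{YZ}. Like them, we use the induction of B{\l}ocki \cite{Blo}.
\item Over trivially valued fields, the envelope property for projective varieties has recently been studied by Wu \cite{Wu} and by Fang--Han--Xia \cite{FHX}, who also use test ideals in characteristic $p$.
\item Mesquita-Piccione--Witt Nystr\"om \cite{MW} prove a Calabi--Yau Theorem for transcendental classes on the non-archimedean space attached to a compact complex K\"ahler manifold. This is an analogue of the trivially valued case, and it relies on complex analysis.
\end{enumerate}
\end{Remark}

\begin{proof}[Proof of Theorem~\ref{t:CY}]
For part 1, consider the functional
\[\Phi:C^0(\Delta)\to\R,\qquad f\mapsto\mathrm E(P_\Delta f)-\int f\,d\mu.\]
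It is continuous, and it is invariant under adding constants since $\mu$ has mass $V$. For any $f$, the function $f':=(P_\Delta f)|_\Delta$ is continuous by Theorem~\ref{t:env}.1. It satisfies $f'\leq f$ and has the same candidates as $f$. Hence $P_\Delta f'=P_\Delta f$ and $\Phi(f')\geq\Phi(f)$. Up to a constant, $f'$ lies in the closure of the set in Theorem~\ref{t:env}.2, which is compact. So $\Phi$ attains its maximum at some $f$.

Set $\varphi:=P_\Delta f$. By Corollary~\ref{c:diff}, we have $\int_\Delta h\,\theta_\varphi^n=\int h\,d\mu$ for all $h\in C^0(\Delta)$. Since $\theta_\varphi^n$ is supported on $\Delta$, this means that $\theta_\varphi^n=\mu$.

For part 2, let $u:=\varphi-\psi$. By Lemma~\ref{l:basic}.2, there is a cofinal set of models $\X$ that carry an ample class of the form $\omega=\theta_\rho$ for a model function $\rho$. We claim that $\langle u,u\rangle_T=0$ for every product $T$ of $n-1$ factors taken from $\theta_\varphi,\theta_\psi,\omega$. We argue by induction on the number of factors $\omega$. If there are none, the claim follows from Lemma~\ref{l:hodge} and
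\[\sum_{j=0}^{n-1}\langle u,u\rangle_{\theta_\varphi^j\wedge\theta_\psi^{n-1-j}}=\int u\,(\theta_\psi^n-\theta_\varphi^n)=0.\]
For the induction step, let $T=\omega\wedge T'$. Using $\omega-\theta_\varphi=dd^c(\rho-\varphi)$ and $dd^cu=\theta_\varphi-\theta_\psi$, we get
\[\langle u,u\rangle_{\omega\wedge T'}=\langle u,u\rangle_{\theta_\varphi\wedge T'}+\langle u,\rho-\varphi\rangle_{\theta_\varphi\wedge T'}-\langle u,\rho-\varphi\rangle_{\theta_\psi\wedge T'}.\]
All three terms vanish, by the induction hypothesis and the Cauchy--Schwarz inequality. This proves the claim.

Applying Cauchy--Schwarz once more, we see that $\langle u,g_x\rangle_{\omega^{n-1}}=0$ for the functions $g_x$ of Lemma~\ref{l:graph}. This says that $\sum_yc_{xy}(u(y)-u(x))=0$ for all $x\in I$. As the graph is connected, the maximum principle shows that $u$ is constant on $I\supseteq\Div(\X)$. Since divisorial points are dense, $u$ is constant.
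\end{proof}

In particular, K\"ahler rigid spaces have pluricomplex Green functions:

\begin{Corollary}
For any divisorial point $x\in X^\an$, the function
\[\varphi_x:=\sup\{\psi\in\CPSH(\theta)\mid\psi(x)\leq0\}\]
is the unique element of $\CPSH(\theta)$ with $\varphi_x(x)=0$ and $(\theta+dd^c\varphi_x)^n=V\delta_x$.
\end{Corollary}
\begin{proof}
Apply Theorems~\ref{t:env} and \ref{t:orth} with $\Delta=\{x\}$ and $f=0$, and then Theorem~\ref{t:CY}.2.
\end{proof}

\begin{Corollary}
The measures $\theta_\varphi^n$ for $\varphi\in\cH(\theta)$ are weakly dense in the set of all positive Radon measures of mass $V$ on $X^\an$.
\end{Corollary}
\begin{proof}
The measures supported on finitely many divisorial points are dense. Each of them is a weak limit of measures $\theta_\varphi^n$ with $\varphi\in\cH(\theta)$, by Theorem~\ref{t:CY}.1 and \S\ref{s:MA}.
\end{proof}

\end{document}
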